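# A two-point maximum principle and optimal uniform bounds for strongly competing systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove optimal interior estimates, independent of the competition rates, for strongly competing systems in every dimension. For the fractional Laplacian we obtain the endpoint $C^{0,s}$ bound for all $s\in(0,1)$. For elliptic and parabolic operators with Dini coefficients, and for the $p$-Laplacian, we obtain the Lipschitz bound. No variational structure or sign condition is needed. The main tool is a maximum principle for the product $u(x)v(y)$ of two segregated subsolutions, which replaces the usual monotonicity formulas. It also proves the sharp Friedland–Hayman inequality for the fractional Laplacian, conjectured by Terracini, Verzini and Zilio, and its analogue for the $p$-Laplacian.

## 1. Introduction

We study the system

$$
\mathcal P u_i=f_i-\operatorname{sgn}(u_i)\sum_{j\ne i}G_{ij},\qquad
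G_{ij}=\beta_{ij}\,a_{ij}\,|u_i|^{\alpha_{ij}}|u_j|^{\alpha_{ji}+\tau},\qquad i=1,\dots,l. \tag{1.1}
$$

Here $\alpha_{ij}>0$ and $\tau\ge0$, and the competition rates $\beta_{ij}=\beta_{ji}\ge 0$ are arbitrary constants. The $f_i$ are bounded functions. The $a_{ij}$ are measurable functions with values in $[\Lambda^{-1},\Lambda]$, not necessarily symmetric in $i,j$. The case $\tau=1$ contains the Gross–Pitaevskii systems, and $\tau=0$ contains the Lotka–Volterra systems.

Write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$, where $B_r(x)\subset\mathbb R^N$ and $N\geq1$. We consider three operators.

* **(F)** $\mathcal P=(-\Delta)^s$ with $0<s<1$. Solutions belong to $L^\infty(\mathbb R^N)$ and satisfy (1.1) in $B_1$ in the sense of distributions. In this case we assume $\tau>0$.
* **(L)** $\mathcal Pu=\partial_tu-\operatorname{tr}(A(x,t)D^2u)-b(x,t)\cdot\nabla u$, with $A$ symmetric, $\Lambda^{-1}I\le A\le\Lambda I$ and $|b|\le\Lambda$. We assume $|A(x,t)-A(y,t')|\le\varpi(|x-y|+|t-t'|^{1/2})$ for a concave modulus $\varpi$ with $\int_0^1\varpi(r)\,dr/r<\infty$. Solutions are bounded in $Q_1$ and locally in $W^{2,1}_q$ for all $q<\infty$.
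* **(P)** $\mathcal P=-\Delta_p$ with $1<p<\infty$. Solutions are bounded weak solutions in $B_1$.

A constant is *structural* if it depends only on $N,l,\Lambda,\alpha_{ij},\tau$ and on $s$, $\varpi$ or $p$. In particular, it does not depend on the $\beta_{ij}$.

**Theorem 1.** Let $u$ solve (1.1). There is a structural constant $C$ such that, for all $i$,

$$
\begin{aligned}
&\text{(F)}&|u_i(x)-u_i(y)|&\le C(\|u\|_\infty+\|f\|_\infty)\,|x-y|^s&&\text{in }B_{1/2},\\
&\text{(L)}&|u_i(x,t)-u_i(y,t')|&\le C(\|u\|_\infty+\|f\|_\infty)\,(|x-y|+|t-t'|^{1/2})&&\text{in }Q_{1/2},\\
&\text{(P)}&|u_i(x)-u_i(y)|&\le C(\|u\|_\infty+\|f\|_\infty^{1/(p-1)})\,|x-y|&&\text{in }B_{1/2}.
\end{aligned}
$$

The spatial exponents are optimal, by Hopf's lemma applied to the segregated limits obtained as $\beta_{ij}\to\infty$. The principle behind Theorem 1 is the following.

**Theorem 2.** (a) Let $u,v:\mathbb R^N\to[-1,1]$ be measurable, continuous in $B_1$, and never simultaneously positive in $B_1$. Suppose that $(-\Delta)^su\le1$ in $B_1\cap\{u>0\}$ and $(-\Delta)^sv\le1$ in $B_1\cap\{v>0\}$. Then

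$$u^+(x)\,v^+(y)\le C(N,s)\,|x-y|^{2s}\qquad\text{for }x,y\in B_{1/2}.$$

(b) Let $u,v:B_1\to[0,1]$ be continuous and $p$-subharmonic where positive, with $uv=0$. Then

$$u(x)\,v(y)\le C(N,p)\,|x-y|^{2}\qquad\text{for }x,y\in B_{1/2}.$$

For $N\ge2$, regard $S^{N-1}$ as the boundary of $S^N_+=\{(x,z)\in S^N:z>0\}$. For an open set $\Omega\subset S^{N-1}$, define

$$
\lambda_s(\Omega)=\inf_{\phi=0\text{ on }S^{N-1}\setminus\Omega}\frac{\int_{S^N_+}z^{1-2s}|\nabla \phi|^2}{\int_{S^N_+}z^{1-2s}\phi^2},\qquad
\gamma_s(\Omega)=\sqrt{\Big(\tfrac{N-2s}2\Big)^2+\lambda_s(\Omega)}-\tfrac{N-2s}2 .
$$

Let $\nu^{ACF}_s$ be the infimum of $\frac12(\gamma_s(\Omega_1)+\gamma_s(\Omega_2))$ over disjoint $\Omega_1,\Omega_2$. This is the exponent in the fractional Alt–Caffarelli–Friedman formula of [TVZ1, TVZ2].

**Corollary 3.** (a) $\nu_s^{ACF}=s$ for all $N\geq2$ and $s\in(0,1)$.

(b) Let $u,v\ge0$ be nonzero continuous functions on $\mathbb R^N$, $p$-harmonic where positive, with $uv=0$. If they are homogeneous of degrees $\gamma_1$ and $\gamma_2$, then $\gamma_1+\gamma_2\ge2$.

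### Previous results and what is new

*Second-order linear operators.* Uniform Hölder bounds go back to [CTV, NTTV]. Soave and Zilio [SZ] proved uniform Lipschitz bounds for positive solutions and the Laplacian. For the variational interaction $\tau=1$, $\alpha_{ij}=\alpha\geq1$, with general reaction terms, they required $\alpha N/(\alpha+1)\le2$. Dias and Tavares [DT] treated divergence-form operators with Lipschitz coefficients when $\alpha\ge1$ and $\alpha N/(\alpha+1)<2$, which forces $N\le3$.

For the Laplacian, Zhang and Zhang removed the restriction on the dimension (see the account in [Z, §1]), and Zhang [Z] treated asymmetric Lotka–Volterra systems with exponents at least one. These two works also give boundary estimates, which we do not consider. For parabolic systems, Hölder bounds are proved in [DWZ], and Lipschitz bounds for the symmetric Lotka–Volterra system in [WZ].

Case (L) contains the theorem of [DT]. It extends that theorem to all dimensions, all positive exponents, sign-changing solutions, measurable asymmetric interactions and parabolic systems.

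*The fractional Laplacian.* Terracini, Verzini and Zilio proved uniform $C^{0,\alpha}$ bounds for all $\alpha<1/2$ when $s=1/2$ [TVZ1], and for small $\alpha$ when $s$ is general [TVZ2]. Tortone and Zilio [TZ] showed that the *limiting* profiles are $C^{0,s}$ if $s\le1/2$. For $s>1/2$ they obtained $C^{0,2s-1}$, and $C^{0,s}$ under additional assumptions. To my knowledge, the uniform endpoint bound in case (F) is new for every $s$.

Corollary 3(a) is the conjecture of Terracini, Verzini and Zilio recorded in [TTV, §1.1]. That paper gives $\nu_s^{ACF}\ge s/2$, also $\nu_s^{ACF}\geq s-1/4$ when $N=2$, and proves that $\nu_s^{ACF}\to1$ as $s\to1$.

*The $p$-Laplacian.* For $p=2$, Corollary 3(b) is the Friedland–Hayman inequality [FH], on which the formula of [ACF] rests. For $N=2$ it follows from the known explicit exponents of sectors. I know of no earlier proof in the remaining cases, and of no earlier version of case (P) for $p\neq 2$.

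### Method and notation

We double the variables as in Ishii and Lions [IL], and use the reflection coupling of Lindvall and Rogers [LR]. The new observation is that the quotient $u(x)v(y)/|x-y|^2$ is exactly critical for this coupling. The same is true of $U(X)V(Y)/(|X-Y|+|X-Y^*|)^{2s}$ for Caffarelli–Silvestre extensions, where $Y^*$ is the mirror image of $Y$.

If a solution has a very large seminorm, these maximum principles force its components to overlap very little. Each component then solves a small perturbation of the homogeneous equation, of the one-phase type studied in [BCN], and this improves the seminorm.

Below, $c$ and $C$ are positive structural constants, and subscripts indicate further dependence. System (1.1) keeps its form under dilations, under multiplication of $u$ by a constant, and under a change of sign of any one component. Pairs with $\beta_{ij}=0$ contribute nothing and are ignored. For any other pair put

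$$m=\alpha_{ij}+\alpha_{ji}+\tau,\qquad k=k_{ij}=\beta_{ij}^{-1/(m+1)},\qquad \mu=\min(|u_i|,|u_j|).$$

Then

$$
G_{ij}\asymp \frac1k\Big(\frac{|u_i|}k\Big)^{\alpha_{ij}}\Big(\frac{|u_j|}k\Big)^{\alpha_{ji}+\tau},\qquad |u_i|^\tau G_{ij}\asymp|u_j|^\tau G_{ji}. \tag{1.2}
$$

For fixed $i$ and a structural $\kappa>0$, specified later, define

$$g(t)=\sum_j k_{ij}^\kappa\,(k_{ij}+t)^{-1-\kappa},\qquad t\ge0.$$

Whatever the values of the $k_{ij}$,

$$
g'\le0,\qquad \int_0^\infty g\le l/\kappa,\qquad t\,g(t)\le l,\qquad t\,|g'(t)|\le(1+\kappa)g(t). \tag{1.3}
$$

## 2. The fractional two-point inequality

For points $X=(x,z)$ and $Y=(y,w)$ of $\mathbb R^N\times[0,\infty)$, set

$$Y^*=(y,-w),\qquad r_1=|X-Y|,\qquad r_2=|X-Y^*|,\qquad \rho=r_1+r_2.$$

**Lemma 2.1.** Let $z,w>0$ and $X\ne Y$. Put $e=(X-Y)/r_1$, $R=I-2e\otimes e$ and $\hat\rho(\xi)=\rho(X+\xi,Y+R\xi)$. Then at $\xi=0$ we have $|\nabla\hat\rho|^2\ge4$ and

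$$
|\nabla_X\rho|^2+|\nabla_Y\rho|^2=\rho\Big(\frac{\rho_z}z+\frac{\rho_w}w\Big)=|\nabla\hat\rho|^2-\rho\,\Delta\hat\rho=\Gamma,
\qquad\text{where }\Gamma=4+\frac{4|x-y|^2}{r_1r_2}.
$$

*Proof.* We have $|\nabla_X\rho|^2=2+2(|x-y|^2+z^2-w^2)/(r_1r_2)$, and symmetrically for $Y$. Their sum is $\Gamma$. Since $r_2-r_1=4zw/\rho$,

$$
\frac{\rho_z}z+\frac{\rho_w}w=\frac1{zw}\Big(\frac{(z+w)^2}{r_2}-\frac{(z-w)^2}{r_1}\Big)=\frac{r_2-r_1}{zw}\Big(1+\frac{|x-y|^2}{r_1r_2}\Big)=\frac\Gamma\rho .
$$

Let $\sigma=|x-y|/r_1$. Write the vertical unit vector as $\frac{z-w}{r_1}e+\sigma e'$, with $e'$ a unit vector orthogonal to $e$. Put $\xi_1=\xi\cdot e$ and $\xi_2=\xi\cdot e'$. The displacement $(\xi,R\xi)$ changes $X-Y$ into $(r_1+2\xi_1)e$, and $z+w$ into $z+w+2\sigma\xi_2$. Hence, for small $\xi$,

$$\hat\rho(\xi)=r_1+2\xi_1+\big|(\sigma r_1,\;z+w)+2\sigma(\xi_1,\xi_2)\big|,$$

with the Euclidean norm of $\mathbb R^2$. At $\xi=0$ this gives $\Delta\hat\rho=4\sigma^2/r_2$ and $|\nabla\hat\rho|^2=4+4\sigma^2+8\sigma^2r_1/r_2$. The remaining claims follow. ∎

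**Proof of Theorem 2(a).**

*Regularization and extension.* Replace $u$ by $u*\varphi_h-\varepsilon$ and $v$ by $v*\varphi_h-\varepsilon$, where $\varphi_h$ is a mollifier and $h$ is small depending on $\varepsilon\in(0,1)$. By uniform continuity, we may thus assume the following:

* $u$ and $v$ are smooth, with bounded derivatives and $|u|,|v|\le2$;
* in $\overline B_{9/10}$, the closed sets $\{u\ge0\}$ and $\{v\ge0\}$ are disjoint, and the respective differential inequalities hold pointwise on them.

It suffices to prove the estimate with a constant independent of $\varepsilon$ and $h$.

Let $L=\Delta+\frac{1-2s}z\partial_z$. The Poisson extension $\tilde U$ of $u$ satisfies $|\tilde U|\le 2$ and $L\tilde U=0$, and $z^{-2s}(\tilde U(x,z)-u(x))\to-c_s(-\Delta)^su(x)$ as $z\to0$, with $c_s>0$ [CS]. Set $U=\tilde U+(c_s+1)z^{2s}$. Then $LU=0$, and

$$
\lim_{z\to0}z^{-2s}\big(U(x,z)-U(x,0)\big)\ge1\qquad\text{if }x\in B_{9/10}\text{ and }u(x)>0. \tag{2.1}
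$$

Define $V$ from $v$ in the same way.

*The maximum point.* Let $\zeta(X)=(\frac9{16}-|X|^2)_+^2$ and $\phi(\rho)=2s\log\rho-\rho^{1/2}$. Define $M$ by

$$M^{2s}=\max\big\{\zeta(X)^{2s}\,U^+(X)\,V^+(Y)\,e^{-\phi(\rho)}:\ |X|\le\tfrac34,\ 0<\rho\le\tfrac1{10}\big\}.$$

The maximum exists, because $U^+(X)V^+(Y)=0$ for small $\rho$ by compactness. Since $\rho=2|x-y|$ when $z=w=0$, it suffices to bound $M$.

Suppose that $M$ is large. At a maximum point $U,V,\zeta$ are positive and

$$\rho\le C\zeta(X)/M. \tag{2.2}$$

In particular $\rho$ is small, and $q:=\rho\phi'(\rho)=2s-\frac12\rho^{1/2}$ lies in $(0,2s)$. Note that $\rho^2\phi''=-q-\frac14\rho^{1/2}$.

If $z=0$ at this point, then $r_1=r_2>0$. So $\rho$ and $\zeta$ are smooth and even in $z$, and they change by $O(z^2)$ when $z$ is raised. By (2.1) this contradicts maximality. Thus $z>0$, and likewise $w>0$.

Put $\chi=2s\log\zeta$, $F=\log U+\chi$ and $H=\log V$. Then $F(X)+H(Y)-\phi(\rho)$ has an interior local maximum. Since $\rho$ is Lipschitz, $|\nabla F|\le C/\rho$ there. From $LU=LV=0$ we get

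$$\Sigma:=(LF+|\nabla F|^2)(X)+(LH+|\nabla H|^2)(Y)=L\chi+2\nabla\chi\cdot\nabla F-|\nabla\chi|^2 .$$

We have $|\nabla\chi|^2+|L\chi|\le C/\zeta$, so (2.2) gives

$$\Sigma\ge-CM^{-1/2}\rho^{-3/2}. \tag{2.3}$$

We now show that $\Sigma\le-\rho^{-3/2}$. Together with (2.3), this bounds $M$.

*Case $X\ne Y$.* Here $\nabla F=\phi'\nabla_X\rho$ and $\nabla H=\phi'\nabla_Y\rho$. Moreover $F(X+\xi)+H(Y+R\xi)-\phi(\hat\rho(\xi))$ has nonpositive Laplacian at $\xi=0$. Since $R$ is orthogonal, Lemma 2.1 gives

$$
\begin{aligned}
\rho^2\Sigma&\le q\rho\,\Delta\hat\rho+\rho^2\phi''|\nabla\hat\rho|^2+(1-2s)q\Gamma+q^2\Gamma\\
&=q(q-2s)\Gamma-\tfrac14\rho^{1/2}|\nabla\hat\rho|^2\le-\rho^{1/2}.
\end{aligned}
$$

*Case $X=Y$.* Here $\rho=2z$. Restricting to the diagonal gives

$$|\nabla F+\nabla H|=2\phi',\qquad L(F+H)\le4\phi''+4(1-2s)\phi'/\rho.$$

Since $\rho(X+\xi,X-\xi)=2z+2|\xi|+O(|\xi|^2)$, maximality also gives $|\nabla F-\nabla H|\le2\phi'$. Hence $|\nabla F|^2+|\nabla H|^2\le4\phi'^2$, and

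$$\rho^2\Sigma\le4q(q-2s)-\rho^{1/2}\le-\rho^{1/2}.\qquad∎$$

**Proof of Corollary 3(a).** The functions $(x_1^\pm)^s$ show that $\nu_s^{ACF}\le s$.

For the converse we first reduce to smooth sets with disjoint closures. Let $\phi_1,\phi_2\ge0$ be admissible for $\Omega_1,\Omega_2$. Then $\phi_0=\min(\phi_1,\phi_2)$ has zero trace. Approximate $\phi_1-\phi_2$ in the weighted $H^1$ norm by a smooth function $\psi$, and let $\pm\varepsilon$ be small regular values of $\psi|_{S^{N-1}}$. The functions $(\pm\psi-\varepsilon)^++\phi_0$ approximate $\phi_1$ and $\phi_2$. They are admissible for the smooth sets $\{\pm\psi>\varepsilon\}\cap S^{N-1}$, which have disjoint closures. Since $\gamma_s(\emptyset)=2s$, we may also assume that both sets are nonempty.

For such a set $\Omega$ there is a nonzero continuous function $u\ge0$, homogeneous of degree $\gamma_s(\Omega)<2s$, which is $s$-harmonic in the cone over $\Omega$ and vanishes outside it ([BB, Theorem 3.2], [TTV, §1]). Let $u,v$ correspond to $\Omega_1,\Omega_2$. Multiplying them by a cutoff equal to $1$ on $B_2$ changes their fractional Laplacians in $B_1$ by bounded functions. Theorem 2(a) then gives $u(rx)v(ry)=O(r^{2s})$ as $r\to0$, for all $x,y$. Hence $\gamma_s(\Omega_1)+\gamma_s(\Omega_2)\ge2s$. ∎

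## 3. Proof of Theorem 1 in case (F)

Write $\mathcal I=-(-\Delta)^s$, and let $[\,\cdot\,]_E$ be the $C^{0,s}$ seminorm on $E$. Fix $s'\in(s,\min(2s,1))$. We use three standard facts.

* **Regularity** [RS, Corollary 2.5]. The $C^{0,s'}(B_{1/2})$ norm of $v$ is at most
$$C\Big(\|\mathcal Iv\|_{L^\infty(B_1)}+\|v\|_{L^\infty(B_1)}+\int|v|(1+|y|)^{-N-2s}\,dy\Big).$$
In particular, each solution of (1.1) is locally $C^{0,s'}$.
* **Touching.** Suppose $v$ is continuous and $\mathcal Iv\ge a$ near $x$ in distributions, for a constant $a$. If $\phi\ge v$ on $\mathbb R^N$, $\phi(x)=v(x)$ and $\phi$ is $C^2$ near $x$, then $\mathcal I\phi(x)\ge a$. This follows by mollification.
* **Getoor's identity** [G]. In $B_R$ we have $\mathcal I(R^2-|y|^2)^s_+=-c(N,s)$.

**Proposition 3.1.** For every $\theta\in(0,1)$ there is $\delta>0$, depending only on $\theta$ and the structure, with the following property. If $u$ solves (1.1) in $B_1$ and

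$$[u_i]_{\mathbb R^N}\le1,\qquad |u_i|\le\delta\ \text{ in }\mathbb R^N,\qquad|f_i|\le\delta\qquad\text{for all }i,$$

then $[u_i]_{B_{1/8}}\le\theta$ for all $i$.

*Proof.* Fix a smooth function $\psi\ge0$ with $\psi(0)=0$ and $\psi(y)=|y|^{3s/2}$ for $|y|\ge1$.

**Step 1: a rough bound.** We claim that, in $\overline B_{3/4}$,

$$|u_i|\,G_{ji}\le C\quad\text{wherever }|u_j|\le|u_i|. \tag{3.1}$$

Let $a=|u_i(x_0)|\ge u_j(x_0)>0$, and put $r^s=a/2$. The function $u_j-2r^s\psi((\cdot-x_0)/r)$ attains its global maximum at a point $x_1\in B_r(x_0)$. There $u_j(x_1)\ge u_j(x_0)$ and $|u_i(x_1)|\ge a/2$. Touching gives $cG_{ji}(x_0)-\delta\le Cr^{-s}$, which proves (3.1).

By (1.2), it follows that $\mu\le C_1k$ in $\overline B_{3/4}$, with $C_1$ structural.

**Step 2: small overlap.** We claim that for every $\varepsilon\in(0,1)$, if $\delta$ is small enough, then $\mu\le\varepsilon k$ in $B_{1/2}$.

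Let $\ell(r)=\max_{\overline B_r}\mu$, and suppose $\ell(1/2)>\varepsilon k$. Then $k<\delta/\varepsilon$. Define $h$ by $h^s=\varepsilon k/2$.

Given $r\in[\frac12,\frac34)$, choose $x_0\in\overline B_r$ with $\mu(x_0)=\ell(r)$, and change signs so that $u_i(x_0),u_j(x_0)>0$. Both functions are at least $\varepsilon k/2$ in $B_h(x_0)$. By (1.2), for small $\delta$ the function

$$v(y)=h^{-s}\big(u_i(x_0+hy)-u_i(x_0)\big)$$

satisfies $\mathcal Iv\ge c_\varepsilon$ in $B_1$. Also $v(0)=0$ and $v\le|y|^s$.

Choose $\vartheta=\vartheta_\varepsilon>0$ with $\vartheta\,\mathcal I\psi<c_\varepsilon$ in $B_1$. The function $v-\vartheta\psi$ has a nonnegative global maximum, which by touching is not attained in $B_1$. So $v(y)\ge\vartheta$ at some point with $1\le|y|\le T_\varepsilon:=\vartheta^{-2/s}$. The same argument applies to $u_j$. We obtain points $x,y\in\overline B_{T_\varepsilon h}(x_0)$ with

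$$u_i(x)\ge\ell(r)+\vartheta h^s,\qquad u_j(y)\ge\ell(r)+\vartheta h^s .$$

Fix an integer $n>4C_1/(\vartheta\varepsilon)$, put $\varrho=1/(4n)$, and suppose $r+\varrho\le\frac34$. The functions $u_i-\ell(r+\varrho)$ and $u_j-\ell(r+\varrho)$ are bounded by $2\delta$. In $B_\varrho(x_0)$ they are never simultaneously positive, and each has fractional Laplacian at most $\delta$ where it is positive. For small $\delta$ we have $T_\varepsilon h<\varrho/2$, and Theorem 2(a), rescaled, gives

$$\big(\ell(r)+\vartheta h^s-\ell(r+\varrho)\big)_+^2\le C\delta^2\varrho^{-2s}(T_\varepsilon h)^{2s}\le(\vartheta h^s/2)^2 .$$

Thus $\ell(r+\varrho)\ge\ell(r)+\vartheta\varepsilon k/4$. After $n$ steps we get $\ell(3/4)>C_1k$, contradicting Step 1.

**Step 3: a scalar inequality.** Take $\kappa=\min(\tau,1)$ in the definition of $g$. We claim that for every $\gamma>0$, if $\delta$ is small enough,

$$|\mathcal Iu_i|\le\gamma+\gamma\,g(|u_i|)\quad\text{in }B_{1/2}. \tag{3.2}$$

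We combine (1.2), (3.1) and Step 2, distinguishing three cases.

* If $|u_i|\ge k$, then $|u_j|\le\varepsilon k$, and $G_{ij}\le C\varepsilon^\tau k^\tau|u_i|^{-1-\tau}$.
* If $|u_i|,|u_j|\le k$, then $kG_{ij}\le C\varepsilon^{\min(\alpha_{ij},\alpha_{ji})}$.
* If $|u_i|\le k$ and $t=|u_j|/k\ge1$, then $kG_{ij}\le C\min(\varepsilon^{\alpha_{ij}}t^{\alpha_{ji}+\tau},\,1/t)$. This tends to zero with $\varepsilon$, uniformly in $t$.

Taking $\varepsilon$ small proves (3.2).

**Step 4: propagation of positivity.** Suppose that $x_0,y_0\in B_{1/8}$ and $|u_i(x_0)-u_i(y_0)|>\theta d^s$, where $d=|x_0-y_0|$. Then $d^s\le2\delta/\theta$. After exchanging the points and changing sign if necessary, the function $v(y)=d^{-s}u_i(x_0+dy)$ has $v(0)\ge\theta/2$. Hence $v\ge\theta/4$ on $\overline B_{r_0}$, where $r_0=(\theta/4)^{1/s}$.

We will choose $T\ge4$ depending on $\theta$, then $\lambda$, then $\gamma$, and finally $\delta$. Replace $k_{ij}$ by $k_{ij}/d^s$ in $g$; this preserves (1.3). For small $\delta$ we have, in $B_{5T}$,

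$$|\mathcal Iv|\le\gamma+\gamma g(|v|),\qquad\text{and}\qquad\mathcal Iv\le\gamma\ \text{ where }v<0.$$

Theorem 2(a), applied to $u_i/\delta$ and $-u_i/\delta$, gives $v(0)v^-(y)\le C\delta^2|y|^{2s}$ for all $y$. (If $x_0+dy\notin B_{1/2}$, this follows directly from $|u_i|\le\delta$.) Also $v^-\le|y|^s$. Taking the geometric mean, we get $v^-\le\gamma|y|^{3s/2}$ for small $\delta$.

Let $\zeta\ge0$ be smooth, zero on $B_{3T}$, and equal to $|y|^{3s/2}$ outside $B_{4T}$. Put $\tilde v=v+\gamma\zeta$ and $J=\frac\theta8\mathbf 1_{B_{r_0/2}}$. On $B_{4T}\setminus B_{r_0}$ we have $\mathcal IJ\ge c_0$, with $c_0=c_0(\theta,T)>0$.

We first show that $\tilde v\ge0$ on $\mathbb R^N$. Otherwise $\tilde v$ has a negative global minimum in $B_{4T}\setminus B_{r_0}$. There $\min\tilde v+J$ touches $\tilde v$ from below, so $c_0\le C_T\gamma$. This is false for small $\gamma$.

Next let $\Phi(t)=t\,(1+\int_0^tg)$. By (1.3) and $\kappa\le1$, the function $\Phi$ is convex and

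$$1\le\Phi'\le C,\qquad t\Phi'(t)-\Phi(t)=t^2g(t).$$

For $r_0\le R\le2T$, put $w_R=\lambda(R^2-|y|^2)^s_+$ and $\phi_R=\Phi(w_R)$. If $y\in B_R$ and $t=w_R(y)$, then for every $y'$,

$$\phi_R(y')-\phi_R(y)\ge\Phi'(t)\big(w_R(y')-w_R(y)\big)+t^2g(t)\,\mathbf 1_{\{|y'|\ge R\}} .$$

Integrating against the kernel of $\mathcal I$ and using Getoor's identity, we obtain

$$\mathcal I\phi_R(y)\ge-C\lambda+c\,\frac{t^2g(t)}{(R-|y|)^{2s}}\ge-C\lambda+c\lambda^2r_0^{2s}\,g(\phi_R(y)).$$

Fix $\lambda>0$ so that $C\lambda\le c_0/2$ and $\phi_{2T}\le\theta/8$.

The inequality $\tilde v>\phi_R$ on $\overline B_R$ holds for $R=r_0$. Suppose it first fails at some $R\le2T$, with contact point $y_1$. Then $r_0<|y_1|\le R$, and $\tilde v\ge\phi_R+J$ on $\mathbb R^N$. The case $|y_1|=R$ is impossible, because $\tilde v$ is $C^{0,s'}$ near $y_1$ and $s'>s$. Therefore touching gives

$$c_0/2+c\lambda^2r_0^{2s}\,g(v(y_1))\le C_T\gamma+\gamma\,g(v(y_1)),$$

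which is false for small $\gamma$. Hence $\tilde v\geq\phi_{2T}$, and so $v\ge\lambda$ in $B_T$.

**Step 5: conclusion.** By (1.3), for small $\gamma$ we now have $|\mathcal Iv|\le\gamma(1+l/\lambda)\le T^{-s}$ in $B_T$. Apply the regularity estimate to $T^{-s}(v(Ty)-v(0))$, which is bounded in absolute value by $|y|^s$. It gives $|v(e)-v(0)|\le CT^{s-s'}$ for $|e|=1$, with $C$ structural. If $T$ was chosen with $CT^{s-s'}<\theta$, this contradicts the choice of $x_0$ and $y_0$. ∎

**Proof of Theorem 1(F).** Let $S=\|u\|_\infty+\|f\|_\infty$ and $[u]_E=\max_i[u_i]_E$. Dividing a solution by $[u]_{\mathbb R^N}+S/\delta$ and applying Proposition 3.1 with $\theta=1/8$ gives

$$[u]_{B_{1/8}}\le\tfrac18[u]_{\mathbb R^N}+CS.$$

If $u$ solves (1.1) in $B_4$, multiply it by a cutoff with values in $[0,1]$ that equals $1$ on $B_2$ and is supported in $B_3$. The product solves (1.1) in $B_1$, with $f$ changed by $O(\|u\|_\infty)$. Its global seminorm is at most $[u]_{B_3}+C\|u\|_\infty$. By scaling, a solution in $B_1$ therefore satisfies

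$$r^s[u]_{B_{r/8}(x)}\le\tfrac18r^s[u]_{B_{3r}(x)}+CS\qquad\text{whenever }B_{4r}(x)\subset B_{3/4}.$$

Let $M$ be the supremum of the left side over these balls. It is finite by local regularity. Treating separately pairs of points at distance less than $r/32$ and at least $r/32$, we get $r^s[u]_{B_{3r}(x)}\le4M+64\|u\|_\infty$. Hence $M\le M/2+CS$, which proves the estimate. ∎

## 4. The local two-point lemma

We treat (L) and (P) together. In case (L) we put $p=2$. In case (P) we regard all solutions as constant in $t$ and take $\varpi(r)=\sqrt r$. In case (L) we may also assume $\varpi(r)\ge\sqrt r$.

If $\mathcal Pu$ is bounded, then $\nabla u$ is continuous (see [To] for (P)). Near a point where $\nabla u\neq0$, the equation is uniformly parabolic or elliptic with continuous leading coefficients, so $u\in W^{2,1}_q$ there for all $q<\infty$. Near such a point define

$$\mathcal Nu=\operatorname{tr}(A_uD^2u)-\partial_tu,$$

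where $A_u=A$ in case (L), and $A_u=I+(p-2)|\nabla u|^{-2}\nabla u\otimes\nabla u$ in case (P). Thus

$$\mathcal Nu=-\mathcal Pu-b\cdot\nabla u\quad\text{in (L)},\qquad\mathcal Nu=-|\nabla u|^{2-p}\,\mathcal Pu\quad\text{in (P)}. \tag{4.1}$$

We use the parabolic form of Bony's maximum principle, a consequence of the Krylov–Tso estimate [Ts]. Suppose $Z\in W^{2,1}_q$ for all $q<\infty$, and $Z$ has a local maximum at $\bar z$ relative to earlier times. Then, for every bounded matrix field $\mathbb A\ge0$,

$$\operatorname*{ess\,lim\,inf}_{z\to\bar z}\ \big(\operatorname{tr}(\mathbb AD^2Z)-\partial_tZ\big)\le0. \tag{4.2}$$

**An adapted distance.** From now on $d=|x-y|$, and $D$ denotes derivatives in $(x,y)$. In case (P) let $\rho=d$. In case (L), fix a probability density $\varphi\in C^\infty_c(B_1\times(0,1))$ and put

$$\rho(x,y,t)^2=\iint\big\langle A^{-1}(x-d\xi,\,t-d^2\sigma)(x-y),\,x-y\big\rangle\,\varphi(\xi,\sigma)\,\mathrm d\xi\,\mathrm d\sigma .$$

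Then $\rho\asymp d$, and $\rho$ is smooth off the diagonal.

Given $\bar z=(\bar x,\bar y,\bar t)$ off the diagonal, we freeze the coefficients as follows.

* In case (L), let $A_0=A(\bar x,\bar t)$ and $\rho_0=\langle A_0^{-1}(x-y),x-y\rangle^{1/2}$.
* In case (P), let $A_0=I+(p-2)e\otimes e$ with $e=(\bar x-\bar y)/|\bar x-\bar y|$, and let $\rho_0=\rho$.

Differentiating the mollifier gives, at $\bar z$,

$$|D(\rho-\rho_0)|\le C\varpi(d),\qquad|D^2(\rho-\rho_0)|+|\partial_t\rho|\le C\varpi(d)/d. \tag{4.3}$$

In both cases the vector $\nu=\nabla_x\rho_0(\bar z)=-\nabla_y\rho_0(\bar z)$ has $|\nu|\asymp1$, and $A_0\nu$ is parallel to $\bar x-\bar y$.

For a constant $K$, define $\omega$ by $\omega(0)=0$ and $\omega'(r)=1-K\int_0^r\varpi(\sigma)\,\mathrm d\sigma/\sigma$.

**Lemma 4.1.** There are structural constants $K$ and $d_0\le1/100$ such that $\frac12\le\omega'(\rho)\le1$ for $d\le d_0$, and the following holds. Let $\eta>0$ and $\Psi\in C^2$, and suppose that

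$$Z=\Psi(u(x,t),v(y,t))-\eta\,\omega(\rho)-E(x,y,t)$$

has a local maximum, relative to earlier times, at a point $\bar z$ with $0<d\le d_0$. Assume that $\mathcal Pu$ and $\mathcal Pv$ are bounded near the corresponding points, that $E$ is $C^2$ near $\bar z$, and that

$$|DE|\le\eta\sqrt d,\qquad|D^2E|+|\partial_tE|\le\eta/\sqrt d\qquad\text{at }\bar z. \tag{4.4}$$

Then $|\Psi_1\nabla u|\asymp|\Psi_2\nabla v|\asymp\eta$ at $\bar z$, where subscripts on $\Psi$ denote partial derivatives. Moreover, there are vectors $\xi_1,\xi_2$ with $|\xi_1|\asymp|\xi_2|\asymp\eta$ and $|\xi_1-\xi_2|\le C\eta\varpi(d)$ such that

$$
\operatorname*{ess\,lim\,inf}_{z\to\bar z}\big(\Psi_1\mathcal Nu+\Psi_2\mathcal Nv\big)+\mathcal Q\le-\eta\,\frac{\varpi(d)}d,
\qquad\mathcal Q=\sum_{a,b=1}^2\frac{\Psi_{ab}}{\Psi_a\Psi_b}\,\xi_a\cdot\xi_b. \tag{4.5}
$$

Here $\mathcal Q$ and $d$ are evaluated at $\bar z$.

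*Proof.* Write $\varpi=\varpi(d)$. We choose $d_0$ after $K$, so the constants below do not depend on $K$. By (4.3) and (4.4), at $\bar z$ we have

$$\Psi_1\nabla u=\eta\omega'\,(\nu+O(\varpi)),\qquad\Psi_2\nabla v=-\eta\omega'\,(\nu+O(\varpi)).$$

For small $d_0$ these vectors have size comparable to $\eta$. Hence $\sigma_1=A_u^{1/2}(x,t)$ and $\sigma_2=A_v^{1/2}(y,t)$ are continuous near $\bar z$. At $\bar z$ both equal $\sigma_0+O(\varpi)$, where $\sigma_0=A_0^{1/2}$. Set

$$n=\frac{\sigma_0\nu}{|\sigma_0\nu|},\qquad R=I-2n\otimes n,\qquad S=\begin{pmatrix}\sigma_1\\ \sigma_2R\end{pmatrix},\qquad\mathbb L=\operatorname{tr}(SS^TD^2)-\partial_t .$$

Let $\xi_1=\Psi_1\sigma_1\nabla u$ and $\xi_2=\Psi_2R\sigma_2\nabla v$. At $\bar z$ both equal $\eta\omega'(\sigma_0\nu+O(\varpi))$. The chain rule gives, almost everywhere near $\bar z$,

$$\mathbb L\,\Psi(u,v)=\Psi_1\mathcal Nu+\Psi_2\mathcal Nv+\mathcal Q,$$

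and $\mathcal Q$ is continuous.

At $\bar z$ we have $S^TD\rho=2\sigma_0\nu+O(\varpi)$. Also $\mathbb L\rho_0=\operatorname{tr}(B^TD_x^2\rho_0\,B)$, where

$$B=\sigma_1-\sigma_2R=2(\sigma_0n)\otimes n+O(\varpi).$$

The vector $\sigma_0n$ is parallel to $\bar x-\bar y$, so by homogeneity it lies in the kernel of $D_x^2\rho_0$. With (4.3), this gives $\mathbb L\rho=O(\varpi/d)$.

Finally $\omega''(\rho)\le-cK\varpi/d$, by concavity of $\varpi$. Therefore

$$\mathbb L(\eta\omega(\rho)+E)\le\eta(C-cK)\varpi/d\qquad\text{at }\bar z.$$

Choose $K$ with $cK\ge C+1$, and apply (4.2). ∎

The key example is $\Psi(a,b)=\sqrt{ab}$. Direct computation gives

$$\Psi_1\Psi_2=\tfrac14,\qquad\mathcal Q=-|\xi_1-\xi_2|^2/\Psi. \tag{4.6}$$

If $\Psi\ge\eta\omega(\rho)$ at $\bar z$, then $\mathcal Q\ge-C\eta\varpi(d)^2/d$. For small $d$, this is negligible against the right side of (4.5).

**Proof of Theorem 2(b) and Corollary 3(b).** Given $\varepsilon>0$, choose a smooth open set $O$ with

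$$\{u\ge\varepsilon\}\cap\overline B_{7/8}\subset O\Subset\{u>0\}.$$

Replace $u$ by the $p$-harmonic function in $O$ with boundary values $(u-\varepsilon)^+$, extended by zero. In $B_{7/8}$ the new function is continuous and lies between $(u-\varepsilon)^+$ and $1$. Do the same for $v$. We may thus assume that, in $B_{7/8}$, the functions are $p$-harmonic where positive and have supports at positive distance.

Let $\zeta(x)=(\frac9{16}-|x|^2)_+^2$. Let $M$ be the maximum of $\zeta(x)\sqrt{u(x)v(y)}/\omega(d)$ over $|x|\le\frac34$ and $0<d\le d_0$. Suppose $M$ is large. At a maximum point, $d\le2\zeta(\bar x)/M$. Put

$$\eta=\frac M{\zeta(\bar x)},\qquad E=M\omega(|x-y|)\Big(\frac1{\zeta(x)}-\frac1{\zeta(\bar x)}\Big).$$

At that point $|DE|\le C\eta d\zeta^{-1/2}$ and $|D^2E|\le C\eta(\zeta^{-1/2}+d/\zeta)$, so (4.4) holds for large $M$. Since $\mathcal Nu=\mathcal Nv=0$, (4.5) and (4.6) give $1\le C\varpi(d)$. This is false for large $M$, which proves Theorem 2(b).

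Corollary 3(b) follows by evaluating the inequality at $(rx,ry)$ and letting $r\to0$. ∎

## 5. Proof of Theorem 1 in cases (L) and (P)

**Proposition 5.1.** There is a structural $\delta>0$ with the following property. If $u$ solves (1.1) in $Q_1$ and

$$|\nabla u_i|\le1,\qquad|u_i|\le\delta,\qquad|f_i|\le\delta\qquad\text{for all }i, \tag{5.1}$$

then $|\nabla u_i(0,0)|\le\frac14$ for all $i$.

*Proof.* **Step 1: two comparison estimates.** For $z_0=(x_0,t_0)\in Q_{3/4}$ and $r\le1/10$,

$$|u_i|\ge|u_i(z_0)|-C_0r\quad\text{in }\overline{Q_r(z_0)}, \tag{5.2}$$

with $C_0\geq 1$ structural. In case (P) this is clear. In case (L), note that $\mathcal P(\pm u_i)\le\delta$ where $\pm u_i>0$. For $t'\in[t_0-r^2,t_0]$, compare $\pm u_i$ on $B_{1/10}(x_0)\times[t',t_0]$ with

$$|u_i(x_0,t')|+r+\frac{|x-x_0|^2+C(t-t')}r .$$

This gives $|u_i(z_0)|\le|u_i(x_0,t')|+Cr$, and (5.2) follows from the gradient bound.

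Next, let $F>0$ and $\ell<w(z_0)$. Then

$$
\mathcal Pw\le-F\ \text{ in }Q_r(z_0)\cap\{w>\ell\}\quad\Longrightarrow\quad\sup_{Q_r(z_0)}w\ge w(z_0)+c\,(Fr^p)^{1/(p-1)}. \tag{5.3}
$$

To see this, let $\psi=|x-x_0|^2+t_0-t$ in case (L), and $\psi=|x-x_0|^{p/(p-1)}$ in case (P). With $\lambda=cF^{1/(p-1)}$ we have $\mathcal P(\lambda\psi)\ge-F/2$. If the conclusion failed, then $w<\ell'+\lambda\psi$ on the parabolic boundary (on $\partial B_r(x_0)$ in case (P)), for some $\ell'\in(\ell,w(z_0))$. Comparison on the set $\{w>\ell'+\lambda\psi\}$ would give $w(z_0)\le\ell'$, a contradiction.

**Step 2: rough bounds.** We claim that $\mu\le C_1k$ in $Q_{7/10}$, with $C_1\geq1$ structural.

Suppose $h=\mu(z_0)>C_1k$, and let $r=h/(2C_0)$. By (5.2) and (1.2), both $G_{ij}$ and $G_{ji}$ are at least $c(h/k)^{m+1}/h$ in $Q_r(z_0)$. If $C_1$ is large, (5.3) shows that each of $|u_i|$ and $|u_j|$ exceeds $3h$ somewhere in $Q_r(z_0)$. By (5.2), $\mu(x_0,t_0-r^2)\ge2h$.

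Now iterate. The values of $\mu$ at least double at each step and never exceed $\delta$. So the total displacement in time is at most $C\delta^2$, and the points stay in $Q_{3/4}$. The iteration therefore continues indefinitely, which contradicts $\mu\leq\delta$. This proves the claim.

Let $z_0\in Q_{3/5}$ with $a=|u_i(z_0)|\ge4C_1k$, and put $r=a/(2C_0)$. In $Q_r(z_0)$ we have $|u_i|\ge a/2$, and hence $|u_j|=\mu$. If $u_j(z_0)\ne0$, apply (5.3) to $\pm u_j$ with $\ell=|u_j(z_0)|/2$. Using also $G_{ij}\le CG_{ji}$ from (1.2), we obtain

$$G_{ij}(z_0)+G_{ji}(z_0)\le C\delta+C\Big(\sup_{Q_r(z_0)}\mu\Big)^{p-1}a^{-p}. \tag{5.4}$$

At a point where $\mu\ge\varepsilon k$, we have $k\le\delta/\varepsilon$ and $G_{ji}\ge c_\varepsilon/k$. So, for $\delta$ small depending on $\varepsilon$, (5.4) implies

$$\mu\ge\varepsilon k\quad\Longrightarrow\quad\max(|u_i|,|u_j|)\le C_\varepsilon k\qquad\text{in }Q_{3/5}. \tag{5.5}$$

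**Step 3: the two-point setup.** For $z_0=(x_0,t_0)\in Q_{1/4}$ let

$$\mathcal D=\{(x,y,t):(x,t)\in\overline{Q_{1/10}(z_0)},\ |x-y|\le d_0\},\qquad E=800\,\delta\,(|x-x_0|^2+t_0-t).$$

Given a continuous function $W\le2\delta$ and $\eta\in(0,1)$, put $Z=W-\eta\omega(\rho)-E$. Suppose that $Z$ has a positive maximum over $\mathcal D$ at $\bar z$. Then $(\bar x,\bar t)\in Q_{1/20}(z_0)$ and $d\le C\delta/\eta$.

Suppose moreover that $W(\bar z)\le Md$. Then $d>0$ and $E(\bar z)\le Md$, so $|DE|\le C\sqrt{\delta Md}$ at $\bar z$. Thus Lemma 4.1 applies once $\delta$ is small depending on $\eta$ and $M$. We record one consequence.

> **(∗)** Let $u,v\in\{\pm u_1,\dots,\pm u_l\}$, let $\ell\ge0$, and let
> $$W=\sqrt{(u(x,t)-\ell)^+(v(y,t)-\ell)^+}-\ell.$$
> If $\delta$ is small depending on $\eta$ and $M$, then $Z$ has no positive maximum at which $W\le Md$.

Indeed, at such a point the gradient bound, Lemma 4.1 and (4.6) give

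$$c\eta\le\Psi_1,\Psi_2\le C/\eta,\qquad c\eta^2\le|\nabla u|,|\nabla v|\le1.$$

The functions $u$ and $v$ are positive near the relevant points, so $\mathcal Pu,\mathcal Pv\le\delta$ there. By (4.1), $\mathcal Nu,\mathcal Nv\ge-C_\eta$. Then (4.5) and (4.6) give

$$\big(1-C\varpi(d)\big)\,\varpi(d)/d\le C_\eta.$$

This is false for small $\delta$, since $\varpi(d)/d\ge d^{-1/2}$ and $d\le C\delta/\eta$.

**Step 4: small overlap.** We claim that for every $\varepsilon\in(0,1)$, if $\delta$ is small enough, then in $Q_{1/4}$

$$|\nabla u_i|\le\varepsilon\ \text{ on }\{u_i=0\},\qquad\text{and}\qquad\mu\le2\varepsilon k. \tag{5.6}$$

For the first claim, use (∗) with $u=u_i$, $v=-u_i$ and $\ell=0$. Here $W\le d$ everywhere, so $Z\le0$. Hence

$$u_i^+(x_0,t_0)\,u_i^-(y,t_0)\le C\eta^2|x_0-y|^2.$$

Let $x_0$ and $y$ approach a zero of $u_i$ symmetrically, along the direction of the gradient. We get $|\nabla u_i|\le C\eta$ at that zero, and we take $\eta$ small.

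For the second claim, put $\ell=\varepsilon k$ and suppose that $u_i(z_0),u_j(z_0)>2\ell$, after changing signs. Then $k\le\delta/\varepsilon$. Let

$$U=(u_i(x,t)-\ell)^+,\qquad V=(u_j(y,t)-\ell)^+,\qquad W=\sqrt{UV}-\ell .$$

Since $Z(x_0,x_0,t_0)>0$, the function $Z$ has a positive maximum at some $\bar z$, and $UV>\ell^2$ there. Because $u_j(\bar y,\bar t)>\ell$, (5.5) gives $|u_i(\bar y,\bar t)|\le C_\varepsilon k$. The symmetric bound also holds. Hence

$$U,V\le C_\varepsilon k+d\qquad\text{at }\bar z.$$

Let $r=\ell/(2C_0+2)$. If $d\ge r$, then $W(\bar z)\le C_\varepsilon d$, which (∗) excludes. So $d<r$. By (5.2), $\mu\ge\ell/2$ in $Q_r(\bar x,\bar t)\cup Q_r(\bar y,\bar t)$. On this connected set $u_i$ and $u_j$ are therefore positive, and for small $\delta$

$$\mathcal Pu_i\le-c_\varepsilon/k,\qquad\mathcal Pu_j\le-c_\varepsilon/k.$$

Let $\mathcal C=B_r(\bar x)\times B_r(\bar y)\times(\bar t-r^2,\bar t\,]\subset\mathcal D$. We claim that

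$$\sup_{\mathcal C}UV\ge UV(\bar z)+c_\varepsilon k^2.$$

In case (P), apply (5.3) to $u_i$ and $u_j$ separately. In case (L), let $\widehat{\mathcal P}$ be the parabolic operator in $(x,y,t)$ whose spatial part is the sum of those of $\mathcal P$ in $x$ and in $y$. On $\mathcal C\cap\{UV>\ell^2\}$,

$$\widehat{\mathcal P}(UV)=V\,\mathcal Pu_i+U\,\mathcal Pu_j\le-c_\varepsilon(U+V)/k\le-c_\varepsilon.$$

So (5.3), in $2N$ space variables, proves the claim.

Since $UV(\bar z)\le C_\varepsilon k^2$, it follows that $\sup_{\mathcal C}W\ge W(\bar z)+c_\varepsilon k$. But $\eta\omega(\rho)+E$ oscillates by at most $C(\eta+\delta)k$ on $\mathcal C$. Choosing $\eta$ small depending on $\varepsilon$, and then $\delta$ small, contradicts maximality. This proves (5.6).

Now take $\kappa=p-1$ in the definition of $g$. Use (5.6) together with (1.2) where $\max(|u_i|,|u_j|)\le4C_1k$, and together with (5.4) elsewhere. For every $\gamma>0$ and all small enough $\delta$, we obtain

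$$|\mathcal Pu_i|\le\gamma+\gamma\,g(|u_i|)\quad\text{in }Q_{1/5}. \tag{5.7}$$

**Step 5: improvement of the gradient.** Let $\Theta''=\frac\kappa{2l}\,g$. By (1.3), $\Theta'$ oscillates by at most $\frac12$ on $[0,\infty)$. For $a,b\ge0$ put

$$\Psi(a,b)=a-b+\Theta(a)+\Theta(b)-2\Theta\Big(\frac{a+b}2\Big).$$

Then $a-b\le\Psi\le a-b+\frac14|a-b|$. For $a>b$, both $\Psi_1$ and $-\Psi_2$ lie in $[1,\frac32]$.

Use Step 3 with $z_0=(0,0)$ and

$$W=\Psi\big(|u_i(x,t)|,|u_i(y,t)|\big)\le2\min(\delta,d).$$

Fix a structural $\eta$ with $\eta\omega(\rho)\le d/4$. It suffices to prove $Z\le0$. Indeed, this gives $|u_i(0,0)|-|u_i(y,0)|\le|y|/4$, which is the desired bound if $u_i(0,0)\ne0$. If $u_i(0,0)=0$, the bound follows from (5.6).

Suppose that $Z$ has a positive maximum at $\bar z$. Let $a>b\geq0$ be the two values of $|u_i|$ there. If $b=0$, move $y$ in the direction $-\nabla_y\rho$. Maximality forces $|\nabla u_i(\bar y,\bar t)|\ge c\eta$, contrary to (5.6) for small $\varepsilon$.

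So $b>0$, and Lemma 4.1 applies with $u,v\in\{\pm u_i\}$. Both gradients are comparable to $\eta$. By (4.1), (5.7) and $g(a)\le g(b)$, the first term in (4.5) is at least $-C-C\gamma g(b)$.

With $\zeta_1=\xi_1/\Psi_1$ and $\zeta_2=\xi_2/\Psi_2$, we have

$$\mathcal Q=\Theta''(a)|\zeta_1|^2+\Theta''(b)|\zeta_2|^2-\tfrac12\Theta''\Big(\frac{a+b}2\Big)|\zeta_1+\zeta_2|^2 .$$

For small $d$,

$$|\zeta_1+\zeta_2|\le\tfrac13|\xi_2|+|\xi_1-\xi_2|\le\tfrac23|\xi_2|\le|\zeta_2| .$$

Since $\Theta''$ is nonincreasing, $\mathcal Q\ge\frac12\Theta''(b)|\zeta_2|^2\ge c\,g(b)$. For small structural $\gamma$, (4.5) now gives $\varpi(d)/d\le C$. This is false for small $\delta$. ∎

**Proof of Theorem 1(L) and (P).** Let $\Delta(x,t)=\frac34-\max(|x|,|t|^{1/2})$. Let $M$ be the maximum of $\Delta\cdot\max_i|\nabla u_i|$ over $\overline{Q_{3/4}}$. If $M>0$, let it be attained at $(x_1,t_1)$, and put $r=\Delta(x_1,t_1)/2$. The function

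$$\tilde u(x,t)=M^{-1}u(x_1+rx,\,t_1+r^2t)$$

solves a system with the same structural constants in $Q_1$, with forcing terms $r^pM^{1-p}f_i$. It satisfies $|\nabla\tilde u_i|\le1$ and $\max_i|\nabla\tilde u_i(0,0)|=\frac12$. By Proposition 5.1, either $\|u\|_\infty>\delta M$ or $\|f\|_\infty>\delta M^{p-1}$. This proves the spatial estimates.

It remains to prove the time estimate in case (L). By the gradient bound just proved, we may rescale a cylinder of fixed size around any point of $Q_{1/2}$, and divide by $C(\|u\|_\infty+\|f\|_\infty)$, so that (5.1) holds and (5.7) holds with $\gamma=1$. In particular $|\mathcal Pu_i|\le1+l/|u_i|$ in $Q_{1/5}$.

Let $r\le1/10$, and assume $a=u_i(0,-r^2)\ge0$ after a change of sign. We must show that $|u_i(0,0)-a|\le Cr$. By (5.2), $|u_i(0,0)|\le a+C_0r$. This suffices if $a\le(C_2+3)r$, where $C_2$ is a large structural constant. Otherwise, the function

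$$\phi=a-r-\frac{|x|^2+C_2(t+r^2)}r$$

is at least $r$ on $\overline{Q_r}$, and lies strictly below $u_i$ at time $-r^2$. A first contact point cannot lie on the lateral boundary, where $|\nabla\phi|=2$. Near an interior contact point we would have $\mathcal Pu_i\ge-C/r$ and $\mathcal P\phi\le(C-C_2)/r$, contradicting (4.2) for large $C_2$. Hence $u_i(0,0)\ge a-(C_2+1)r$. ∎
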